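# Vertex-reinforced random walk converges to a stable equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that whenever a linearly vertex-reinforced random walk has finite range, its occupation measure converges to a stable equilibrium of the replicator dynamics. This settles conjectures of Pemantle (1992) and of Benaïm and Tarrès (2011). We also prove that the range is almost surely finite on every bounded-degree graph if the initial weights are small, and we extend Tarrès's five-point theorem to triangle-free graphs. Unstable limits are excluded by applying the non-convergence scheme of Raimond and Tarrès to the difference of two walks.

## 1. Introduction

Let $G=(V,\sim)$ be a connected, locally finite graph with at least one edge; loops are allowed. Let $A=(a_{ij})$ be symmetric and nonnegative, with $a_{ij}>0$ exactly when $i\sim j$. Fix a starting vertex $X_0$ and initial weights $w_j>0$, and put
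$$L_j(k)=\#\{0\le i\le k:X_i=j\},\qquad Z_j(k)=w_j+L_j(k),\qquad N(k)=AZ(k).$$
The vertex-reinforced random walk (VRRW) is defined by
$$\mathbb P(X_{k+1}=j\mid X_0,\dots,X_k)=a_{X_kj}Z_j(k)/N_{X_k}(k).$$
Let $\mathcal R$ be the set of vertices visited infinitely often. Write $\partial S$ for the outer boundary of $S\subset V$.

A probability vector $x$ with finite support $S$ is an *equilibrium* if $(Ax)_j=H(x):=x\cdot Ax$ for all $j\in S$. It is *stable* if the replicator field $x_j((Ax)_j-H(x))$, linearized on the simplex, has no positive eigenvalue. Equivalently:

* **(S1)** $(Ax)_j\le H(x)$ for all $j$;
* **(S2)** $y\cdot Ay\le0$ whenever $y$ is supported in $S$ and $\sum_jy_j=0$.

It is *strictly stable* if, in addition, (S1) is strict outside $S$.

### Previous results

* Pemantle [P] proved that $L(k)/k$ converges on a finite graph when all off-diagonal entries of $A$ are positive and all principal minors are nonzero. His Conjecture 1 is that no nondegeneracy assumption is needed.
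* On $\mathbb Z$, Pemantle and Volkov [PV] proved that the range is a.s. finite, and Tarrès [T2] proved that $|\mathcal R|=5$ a.s.
* For adjacency matrices and $w\equiv1$, Volkov [V] proved that the range is finite with positive probability on bounded-degree graphs, and almost surely on bounded-degree trees. He conjectured almost sure finiteness on all bounded-degree graphs.
* Limic and Volkov [LV] found the almost sure limit on complete graphs with leaves attached.
* Benaïm and Tarrès [BT] proved that, with positive probability, the walk localizes and $L(k)/k$ converges near any given strictly stable equilibrium. They conjectured that on the event of localization, $L(k)/k$ converges to a stable equilibrium and $\mathcal R\subset S\cup\partial S\cup\partial\partial S$, with $\mathcal R=S\cup\partial S$ in the strictly stable case, which should be generic.

### New results

**Theorem 1.** *Almost surely on the event that the range is finite, $L(k)/k$ converges to a stable equilibrium $x$. If $S$ is its support, then*
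$$\frac{\log Z_j(k)}{\log k}\to\frac{(Ax)_j}{H(x)}\quad(j\in V),\qquad S\cup\partial S\subset\mathcal R\subset S\cup\partial S\cup\partial\partial S .$$
*If $x$ is strictly stable, then $\mathcal R=S\cup\partial S$.*

This proves the conjectures of Pemantle and of Benaïm and Tarrès. The genericity assertion is elementary. For generic $A$, the support $S$ of a stable equilibrium is a clique [BT, Remark 2] and $A_{S\times S}$ is invertible. So $A_{S\times S}$ determines $x$, and for $j\in\partial S$ the equation $(Ax)_j=H(x)$ is a nontrivial affine condition on the other entries of $A$.

In the next two theorems, $G$ has no loops and $A$ is its adjacency matrix.

**Theorem 2.** *If all degrees are at most $\Delta$ and $w_*:=\sup_jw_j<1/(30\Delta^2)$, then the range is almost surely finite.*

**Theorem 3.** *If $G$ is triangle-free, then for any initial weights the limit in Theorem 1 is almost surely strictly stable. Thus $S$ spans a maximal complete bipartite subgraph and $\mathcal R=S\cup\partial S$.*

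These have two concrete consequences.

* On every bounded-degree tree with $w\equiv1$, the set $\mathcal R$ is a.s. a ball of radius 2. This uses Volkov's theorem.
* On $\mathbb Z^d$ with $w_*<1/(120d^2)$, it is a.s. either a ball of radius 2 or a unit square together with its outer boundary. For $d=2$ these have 13 and 12 sites.

To my knowledge, Theorem 2 is the first almost sure localization result for linear VRRW on $\mathbb Z^d$ with $d\ge2$. It does not cover $w\equiv1$, so Volkov's conjecture in its original form remains open.

### Method

Raimond and Tarrès [RT], developing [T1], exclude a trap in three steps. If the remaining noise has size $\alpha$, a displacement by a large multiple of $\alpha$ has conditional probability bounded below. Later noise is unlikely to undo it, even without strict repulsion. Lévy's zero–one law then concludes.

Their theorems do not apply directly here, because $\alpha$ depends on random bottlenecks and the remainder terms can be much larger than $\alpha$. We therefore apply their scheme to the difference of two walks, in which the large remainders cancel. We produce the displacement by a change of measure of bounded entropy. Comparison with a perturbed walk also appears in [T2].

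We first need convergence, although the walk may mix too slowly for stochastic approximation to apply. Section 2 obtains a form of convergence from a counting inequality that requires no mixing.

**Notation.** $|\cdot|$ is the $\ell^1$ norm, and $y_K=\sum_{j\in K}y_j$. The positive constants $c,C$ may change from line to line. In pathwise statements, they and the $o(\cdot)$ terms may depend on the path.

## 2. Counting steps by level

In this section, either $V$ is finite or the hypotheses of Theorem 2 hold. Let $\mathbb P_k,\mathbb E_k$ denote conditioning on $X_0,\dots,X_k$. Call $\nu_k=N_{X_k}(k)$ the *level* of step $k$, and set
$$n_j(M)=\#\{k:X_k=j,\ \nu_k<M\},\qquad \rho(M)=n(M)/M,$$
$$I(M)=\sum_k(M-\nu_k)_+=\int_0^M|n(u)|\,du,\qquad \beta_k^\varepsilon=\mathbb P_k\big(\nu_{k+1}\ge(1+\varepsilon)\nu_k\big).$$

**Lemma 4.** *We have $\mathbb E|n(M)|\le CM$ for $M\ge1$. Almost surely:*

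(a) *$|\rho(M)|\to m$ and $I(M)/M^2\to m/2$ for some $m\in(0,\infty)$;*

(b) *$\sum_{k:M\le\nu_k<M'}1/\nu_k\ge m\log(M'/M)-o(1)$ as $M\to\infty$, uniformly in $M'\ge M$;*

(c) *$\sum_k\beta^\varepsilon_k/\nu_k<\infty$ for every $\varepsilon>0$.*

*Proof.* **The basic inequality.** Fix $M\ge1$. For now, restrict all sums over steps, including those defining $n$ and $I$, to $k\le k^*<\infty$.

After a visit to $y$ at time $i$, each later step $k$ increases $N_y$ by $a_{X_ky}$. Hence $\sum_{k>i}a_{X_ky}1_{\{N_y(k)<M\}}\le(M-\nu_i)_+$. Summing over $i$, with $L(-1)=0$, gives
$$\sum_k\sum_ya_{X_ky}L_y(k-1)1_{\{N_y(k)<M\}}\le I(M).$$
Put $\chi_k=1_{\{\nu_k<M\}}$, $p_k=\mathbb E_k\chi_{k+1}$ and $\bar\nu_k=\min(\nu_k,2M)$. Since $\nu_kp_k\le\sum_ya_{X_ky}Z_y(k)1_{\{N_y(k)<M\}}$, we get
$$\sum_k\bar\nu_kp_k\le I(M)+r(M),\qquad r(M):=\sum_k\frac{\bar\nu_k}{\nu_k}\sum_ya_{X_ky}(w_y+1_{\{y=X_k\}})1_{\{N_y(k)<M\}}.$$

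On the other hand, every term $(\bar\nu_k-M)(\chi_{k+1}-\chi_k)$ is nonnegative. Summing these terms gives
$$\sum_k\bar\nu_k\chi_{k+1}\ge\sum_k\nu_k\chi_k+\mathcal D(M)-M,\qquad \mathcal D(M):=\sum_k(M-\nu_k)1_{\{\nu_k<M\le\nu_{k+1}\}}.$$
As $\sum_k\nu_k\chi_k=M|n(M)|-I(M)$, the last two displays give, for almost every $M$,
$$M^3\frac{d}{dM}\frac{I(M)}{M^2}+\mathcal D(M)\le M+r(M)+\mathcal M(M),\tag{1}$$
where $\mathcal M(M)=\sum_k\bar\nu_k(\chi_{k+1}-p_k)$ has mean zero.

**A priori bounds.** We claim that, uniformly in $k^*$,
$$\mathbb E|n(M)|\le CM,\qquad \mathbb E\,r(M)\le CM^{3/2}.\tag{2}$$

Suppose $V$ is finite. Every visit to $j$ after time 0 follows a visit to a neighbour, so $N_j\ge c(L_j-1)$ and $|n(M)|\le CM$. Also $\sum_ka_{X_ky}1_{\{N_y(k)<M\}}\le M$ for each $y$, so $r(M)\le CM$.

Under the hypotheses of Theorem 2, put
$$b_k=\nu_k^{-1}\sum_{y\sim X_k}N_y(k)^{-1/2},\qquad \vartheta_k=Z_{X_k}(k)^{-1}\nu_k^{-1/2}.$$
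Then $r(M)\le2w_*M^{3/2}\sum_kb_k$ and $\mathbb E_k\vartheta_{k+1}\le b_k$. Since $N_y(k)\ge Z_{X_k}(k)$ for $y\sim X_k$,
$$b_k\le\Delta\big(\vartheta_k\nu_k^{-3/2}\big)^{1/2}\le\tfrac12\vartheta_k+\tfrac12\Delta^2\nu_k^{-3/2}.$$
Thus $B:=\mathbb E\sum_kb_k$ satisfies $B\le\vartheta_0+\Delta^2\,\mathbb E\sum_k\nu_k^{-3/2}$.

Let $Q=\sup_{M\ge1}\mathbb EI(M)/M^2$, which is finite because $k^*<\infty$. For $k\ge1$ we have $\nu_k\ge1$, so $\nu_k^{-3/2}=\frac{15}4\int_1^\infty(M-\nu_k)_+M^{-7/2}dM$. Hence $B\le C+\frac{15}2\Delta^2Q$. Dividing (1) by $M^3$, integrating and taking expectations gives
$$Q\le2+4w_*B\le C+30w_*\Delta^2Q .$$
So $Q$ and $B$ are bounded uniformly in $k^*$. Since $|n(M)|\le I(2M)/M$, this proves (2).

**Conclusion.** Let $k^*\to\infty$. Then (1) and (2) persist, and $\mathbb E\mathcal M(M)^2\le4M^2\,\mathbb E|n(M)|\le CM^3$. So $e(M):=M+r(M)+|\mathcal M(M)|$ has mean at most $CM^{3/2}$, and $\int_1^\infty e(u)u^{-11/4}du<\infty$ a.s.

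By (1), the function $I(M)/M^2+\int_M^\infty e(u)u^{-3}du$ is nonincreasing. Therefore $I(M)/M^2$ has a limit $m/2$, and
$$I(M)/M^2\ge m/2-O(M^{-1/4}).$$
Convexity of $I$ gives $|\rho(M)|\to m$, and $\nu_k\le C(k+1)$ gives $m>0$. This proves (a). Part (b) follows from the identity
$$\sum_{k:\nu_k<M}\frac1{\nu_k}=|\rho(M)|+\frac{I(M)}{M^2}+2\int_0^M\frac{I(u)}{u^3}\,du.$$
Finally, (1) gives $\mathbb E\int_1^\infty\mathcal D(M)M^{-3}dM<\infty$. A step with $\nu_k\ge1$ and $\nu_{k+1}\ge(1+\varepsilon)\nu_k$ contributes at least $c_\varepsilon/\nu_k$ to this integral, which proves (c). ∎

**Proposition 5.** *Almost surely, $\rho(M)$ converges in $\ell^1$ to a finitely supported vector $q\ne0$ with $Aq=1$ on its support. Moreover,*
$$\sum_k\nu_k^{-1}1_{\{(Aq)_{X_k}<1\}}<\infty.\tag{3}$$

*Proof.* We use two simple facts. First, by monotonicity and Lemma 4(a),
$$|n(M')-n(M)|=m(M'-M)+o(M')\qquad(M'\ge M\to\infty).\tag{4}$$
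Second, if $c_k\ge0$ and $\sum c_k/\nu_k<\infty$, then $\sum_{k:\nu_k<M}c_k=o(M)$, by dominated convergence.

**Step 1: a lower bound on $\rho\cdot A\rho$.** If $N_y(k)<M$, then $L_y(k)\le n_y(M)$. Hence
$$\nu_k(1-\beta_k^\varepsilon)\le\big(An((1+\varepsilon)\nu_k)\big)_{X_k}+C.$$
By (4), $1-(A\rho(\nu_k))_{X_k}\le\beta_k^\varepsilon+C\varepsilon+o(1)$. Lemma 4(c) now gives, for every $\eta>0$,
$$\sum_k\nu_k^{-1}1_{\{(A\rho(\nu_k))_{X_k}\le1-\eta\}}<\infty.\tag{5}$$
Order pairs of steps by level. Using (5) and $\sum_{k:\nu_k<M}\nu_k\sim mM^2/2$, we get
$$n(M)\cdot An(M)\ge2\sum_{k:\nu_k<M}(An(\nu_k))_{X_k}\ge(m-o(1))M^2.\tag{6}$$

**Step 2: neighbours are synchronized.** Write $n=n(M)$. Let $k_j=k_j(M)\in[-1,\infty]$ be the supremum of the times at which $N_j<M$, and put $\ell_{ji}=L_i(k_j)$. Then $n_j=L_j(k_j)$ and $\sum_ia_{ji}\ell_{ji}\le M$. By (6),
$$\sum_{i,j}a_{ji}n_j(\ell_{ji}-n_i)+\sum_jn_j\Big(M-\sum_ia_{ji}\ell_{ji}\Big)=M|n|-n\cdot An\le o(M^2).$$
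The terms of the second sum are nonnegative. The negative parts of the terms of the first sum add up to
$$\sum_{k:\nu_k<M}\sum_ja_{X_kj}n_j1_{\{N_j(k)\ge M\}}\le M\sum_{k:\nu_k<M}\mathbb P_k(\nu_{k+1}\ge M),$$
because $n_j\le Z_j(k)$ when $N_j(k)\ge M$. Steps with $(1+\varepsilon)\nu_k\le M$ contribute $o(M^2)$, by Lemma 4(c). The others contribute at most $C\varepsilon M^2+o(M^2)$, by (4). Since $\varepsilon$ is arbitrary,
$$\sum_{i,j}a_{ji}n_j|\ell_{ji}-n_i|=o(M^2),\qquad \sum_j\rho_j\,|(A\rho)_j-1|\to0.\tag{7}$$

**Step 3: a logarithmic identity.** Fix $c>0$. We claim that as $M\to\infty$,
$$\log\frac{n_j(M')}{n_j(M)}=\sum_{k:M\le\nu_k<M'}\frac{a_{jX_k}}{\nu_k}+o(1),\tag{8}$$
uniformly over $M'\ge M$ and over $j$ with $\rho_j(M),\rho_j(M')\ge c$.

As in [T2], consider the martingale
$$Y_j(k)=\sum_{i<k}\Big(\frac{1_{\{X_{i+1}=j\}}}{Z_j(i)}-\frac{a_{X_ij}}{\nu_i}\Big).$$
By Doob's inequality, its squared oscillation after $L_j$ reaches $2^r$ has conditional mean at most $C2^{-r}$. Call $(j,r)$ *relevant* if $L_j$ reaches $2^r$ while $N_j<2^{r+1}/c$. For each $r$ there are at most $2^{-r}|n(2^{r+1}/c)|$ relevant pairs, and this number has bounded mean. So the squared oscillations are a.s. summable over the relevant pairs.

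Taking $2^r\le cM<2^{r+1}$, we obtain (8) with the sum taken over $k_j(M)<k\le k_j(M')$ instead. By (7), the sets $\{k\le k_j(M)\}$ and $\{k:\nu_k<M\}$ differ in only $o(M)$ visits to neighbours of $j$. At each such visit, either $\nu_k\ge M$ or $\nu_k\ge a_{X_kj}n_j(M)\ge c'M$. So these visits contribute $o(1)$. The same holds at $M'$, and (8) follows.

**Step 4: convergence.** We adapt the relative entropy argument of Losert and Akin [LA]. There are $M_r\to\infty$ and vectors $q^r\ge0$, with supports of bounded size, such that $|\rho(M_r)-q^r|\to0$ and all entries of $q^r$ and $Aq^r$ lie in one finite set.

For finite $V$, take any limit point of $\rho$. In the bounded-degree case, (7) shows that all but $o(1)$ of the mass of $\rho$ lies in $\{A\rho\ge1/2\}$, a set of at most $2\Delta|\rho|$ vertices. Pass to a subsequence along which these sets, together with their neighbourhoods, are isomorphic and the restrictions of $\rho$ converge. Let $q^r$ be the corresponding copies of the limit.

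In both cases $|q^r|=m$, and $Aq^r=1$ on the support of $q^r$, by (7). Choose $\eta>0$ such that nonzero entries of $q^r$ are at least $2\eta$, and entries of $Aq^r$ below 1 are at most $1-2\eta$. Choose $\varepsilon\in(0,\eta)$ with $\varepsilon\sup a_{ij}\le\eta$.

Suppose $|\rho-q^r|\le\varepsilon$ throughout $[M_r,M']$. By (8),
$$\sum_jq_j^r\log\frac{\rho_j(M')}{\rho_j(M_r)}=\sum_{k:M_r\le\nu_k<M'}\frac{(Aq^r)_{X_k}}{\nu_k}-m\log\frac{M'}{M_r}+o(1).$$
By (5), the sum of $1/\nu_k$ over those of these steps with $(Aq^r)_{X_k}<1$ is $o(1)$. By Lemma 4(b), the right side is therefore at least $-o(1)$. So $\sum_jq^r_j\log(q^r_j/\rho_j(M'))\le o(1)$. Since $|\rho(M')|=m+o(1)$, Pinsker's inequality gives $|\rho(M')-q^r|=o(1)$ as $r\to\infty$, uniformly in such $M'$.

The jumps of $\rho$ tend to zero by (4). So for large $r$, the distance $|\rho-q^r|$ never reaches $\varepsilon$ after $M_r$, and $\sup_{M\ge M_r}|\rho(M)-q^r|\to0$. Thus $\rho$ is Cauchy. By (7), its limit satisfies $Aq=1$ on its support, which is therefore finite. Finally, (5) gives (3). ∎

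**Proof of Theorem 2.** Only finitely many new vertices can be discovered from the finite set $\{Aq\ge1\}$. From any other vertex, step $k+1$ discovers a new vertex with conditional probability at most $\Delta w_*/\nu_k$. These probabilities are summable by (3), and the conditional Borel–Cantelli lemma concludes. ∎

## 3. Convergence on finite graphs

Until it leaves a finite connected set $R\ni X_0$, the walk agrees with the VRRW on the subgraph induced by $R\cup\partial R$. There are countably many such $R$, and for vectors supported in $R$ the stability conditions agree in the two graphs. It therefore suffices to prove Theorems 1 and 3 for **finite $V$**, which we now assume.

### 3.1 Continuous time

We use the classical Gamma representation of Yule processes; compare [T3, ST]. Let $W_j$ be independent Gamma variables with shape $Z_j(0)$ and scale 1. Given $W$, let $X(t)$ start at $X_0$ and jump from $i$ to $j$ at rate $a_{ij}z_j(t)$, where
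$$z_j(t)=W_je^{(AT(t))_j},\qquad T_i(t)=\int_0^t1_{\{X(s)=i\}}ds,\qquad v=z/|z|.$$
Let $Z_j(t)$ be $Z_j(0)$ plus the number of jumps to $j$, including jumps along loops. Let $\mathcal F_t$ be generated by the jumps up to time $t$. Their likelihood depends on $W$ through $\prod_jW_j^{Z_j(t)-Z_j(0)}e^{W_j-z_j(t)}$. Hence
$$\text{given }\mathcal F_t,\text{ the }z_j(t)\text{ are independent Gamma variables with shapes }Z_j(t).\tag{9}$$
So the $\mathcal F_t$-intensities are $a_{ij}Z_j(t)$, and the jump chain is the VRRW. Given $W$, the compensator of $Z_j(t)-Z_j(0)$ is $z_j(t)-z_j(0)$. Thus either $Z_j$ and $z_j$ are both bounded, or $Z_j\sim z_j\to\infty$.

Let $S$ be the support of $q$, and write $[f]=f(t')-f(t)$. As $t\to\infty$, uniformly in $t'\ge t$,
$$\begin{aligned}&[T_j]=(q_j+o(1))[\log z_j]+o(1)&&(j\in S),\\ &[T_j]=o(1+t'-t),\quad v_j(t)\to0&&(j\notin S).\end{aligned}\tag{10}$$
To see this, note that the holding times have means $1/\nu_k$, and $\sum\nu_k^{-2}<\infty$. So, up to a convergent term, $T_j$ equals
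$$\sum_{k:X_k=j,\ \nu_k<M}\frac1{\nu_k}=\rho_j(M)+\int_0^M\rho_j(u)\frac{du}u\qquad\text{at }M=N_j .$$
If $N_j\to\infty$, then $Z_j/N_j\to q_j$ and $N_j\sim(Az)_j$, whose logarithm is Lipschitz in time. Otherwise $j$ is visited finitely often. This proves (10). In the same way, (3) gives
$$T_j(\infty)<\infty\quad\text{whenever }(Aq)_j<1.\tag{11}$$

Let $P_{o,z}$ be the law of the Markov process $(X,z)$ started at $(o,z)$. A measurable set $\mathcal E$ of trajectories *holds eventually* if the trajectory shifted by $t$ lies in $\mathcal E$ for all large rational $t$. Lévy's zero–one law gives:

**(L)** *Almost surely on the event that $\mathcal E$ holds eventually, $P_{X(t),z(t)}(\mathcal E)\to1$ as $t\to\infty$ along the rationals.*

Indeed, for $t\ge t_0$ this probability dominates the conditional probability, given $W$ and $\mathcal F_t$, that all rational shifts after $t_0$ lie in $\mathcal E$. We use (L) for countable families of sets $\mathcal E$, approximating random parameters by rationals.

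### 3.2 The size of the noise

Let $K\subset V$, and let $s\mapsto\delta_s\in[0,1]$ be 1-Lipschitz. The *tilted law* $P'_{o,z}$ multiplies the rates of jumps from $K^c$ into $K$ by $1+\delta_s$. Taking $\delta\equiv0$ gives $P_{o,z}$. The tilted rates are $c_{ij}/\mu_i$, where
$$\mu_i=z_i(1+\delta_s1_{\{i\in K\}}),\qquad c_{ij}=c_{ji}=a_{ij}z_iz_j(1+\delta_s1_{\{i\in K\text{ or }j\in K\}}).$$
The logarithms of $z_i$, $\mu_i$ and the nonzero $c_{ij}$ are uniformly Lipschitz in time.

**Lemma 6.** *For each $\theta<\infty$, we have $E'_{o,z}\int_0^\theta ds/z_{X(s)}(s)\le C_\theta/z_o$. The same holds if all jumps across a given cut are suppressed.*

*Proof.* Restrict to the component of $o$, and put $u_i=E'T_i(\theta)/z_i(0)$. The expected number of jumps from $i$ to $j$ is within a factor $C_\theta$ of $u_ia_{ij}z_i(0)z_j(0)$. A set $U\not\ni o$ is exited no more often than it is entered, so $\min_Uu\le C_\theta^2\max_{U^c}u$. Applying this to the upper level sets of $u$ gives $\max u\le C_\theta^{2|V|}u_o\le C_\theta^{2|V|}\theta/z_o$. ∎

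Fix $S$ and $c>0$. Call a state $(o,z)$ *good* if $o\in S$, $z_j\ge c|z|$ on $S$, and $z_j\le|z|^{1/2}$ outside $S\cup\partial S$. Say that $U\subset V$ *splits* $S$ if both $U$ and $U^c$ meet $S$. Define
$$\kappa_U=\sum_{i\in U,\,j\notin U}a_{ij}z_iz_j,\qquad \kappa=\min\Big(|z|^2,\min_{U\text{ splits }S}\kappa_U\Big),\qquad\alpha(z)=\sqrt{|z|/\kappa}.$$
The *noise* is $\xi(s)=T(s)-\int_0^s\mu/|\mu|\,dr$.

**Lemma 7.** *From a good state, $E'_{o,z}\sup_{s\le\theta}|\xi(s)|\le C_{\theta,c}\,\alpha(z)$.*

*Proof.* We have $\xi_i=\sum_{j\ne i}\xi_{ij}$, where
$$\xi_{ij}(s)=\int_0^s\omega\Big(\frac{1_{\{X=i\}}}{\mu_i}-\frac{1_{\{X=j\}}}{\mu_j}\Big)dr,\qquad\omega=\frac{\mu_i\mu_j}{|\mu|}.$$
Let $R$ be the effective resistance between $i$ and $j$ for the conductances $c_{\cdot\cdot}$. Both $\omega$ and $R$ vary by bounded factors on $[0,\theta]$, so we use their initial values in the bounds. Lemma 6 gives $E'\sup|\xi_{ij}|\le C\omega/|z|$.

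For a second bound, let $\varphi\in[0,R]$ be the voltage of the unit current from $i$ to $j$. Its Dirichlet energy is $R$. By the matrix-tree formula, its values are ratios of polynomials in the conductances with nonnegative coefficients, so $|\dot\varphi|\le CR$.

The integrand of $\xi_{ij}$ is minus the jump generator applied to $\omega\varphi$. By Dynkin's formula, $\xi_{ij}$ is $O(\omega R)$ plus a martingale whose bracket is at most $C\omega^2R\int_0^\theta ds/z_X$. Using Lemma 6 again,
$$E'\sup|\xi_{ij}|\le C\omega\min\Big(\frac1{|z|},\ R+\sqrt{R/|z|}\Big)\le C\omega\min\Big(\frac1{|z|},\sqrt{R/|z|}\Big).$$
Note that $\omega\le2\min(z_i,z_j)$ and $\alpha\ge|z|^{-1/2}$. If $i$ or $j$ lies outside $S\cup\partial S$, then $\omega/|z|\le2\alpha$.

Otherwise, observe that any two vertices of $S$ are joined by a path whose edges have conductance at least $\kappa/|V|^2$. So
$$R\le C\Big(\frac1{z_i|z|}+\frac1{z_j|z|}+\frac1\kappa\Big),$$
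and $\omega^2R/|z|\le C\alpha^2$. ∎

Call a trajectory *good* if it visits $S$ in every unit time interval and its state is good whenever $X\in S$. Suppose $\mathcal E$ consists of good trajectories with $\alpha(z(s))\le C\alpha(z(0))e^{\gamma s}$ for all $s$, where $\gamma\in\mathbb R$. Restart the process at its first visit to $S$ in $[r-1,r]$ and apply Lemma 7. From a good initial state this gives
$$E'_{o,z}\Big[1_{\mathcal E}\sup_{r\le s\le r+1}|\xi(s)-\xi(r)|\Big]\le C\alpha(z)e^{\gamma r}\qquad(r=0,1,\dots).\tag{12}$$

### 3.3 Convergence

Proposition 5 does not compare the weights of different components of $S$ at a given time. We do that now.

**Proposition 8.** *Almost surely, the trajectory is eventually good for some $c>0$, $\alpha(z(t))\to0$, and $v(t)\to x:=q/|q|$.*

*Proof.* By (10), for some $c>0$ the following set $\mathcal E$ holds eventually:

* at least half of every unit time interval is spent in $S$;
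* for $j\in S$, $T_j(\infty)=\infty$, and $c[T_j]-1\le[\log z_j]\le c^{-1}[T_j]+1$ on every interval.

**Step 1: the weights on $S$ are comparable.** Suppose that $S=S_+\sqcup S_-$, with $o\in S_+$ and $S_-\neq\emptyset$, and that $\min_{S_+}z\ge\Lambda\ell$, where $\ell=\max_{S_-}z$. We claim that $P_{o,z}(\mathcal E)\le C/\Lambda$.

For $j\in S_+$ and $r\ge1$, let $\sigma_{j,r}$ be the time when $T_j$ reaches $r/(8|S|)$. At that time the walk is a.s. at $j$, and on $\mathcal E$ we have $z_j\ge\Lambda\ell e^{cr/(8|S|)-1}$. Let $\mathcal I$ be the union of $[0,1]$ and all the intervals $[\sigma_{j,r},\sigma_{j,r}+1]$. By Lemma 6,
$$E_{o,z}\Big[1_{\mathcal E}\int_{\mathcal I}ds/z_X\Big]\le C/(\Lambda\ell).$$
On $\mathcal E$, let $t^*$ be the time when $T_{S_-}$ reaches $1/4$. In each unit interval before $t^*$, the walk spends time at least $1/4$ in $S_+$, so the interval contains some $\sigma_{j,r}$. Thus $[0,t^*]\subset\mathcal I$. Up to $t^*$ the weights on $S_-$ are at most $C\ell$, so $\int_{\mathcal I}ds/z_X\ge c'/\ell$. This proves the claim.

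By (L), for large $\Lambda$ no such splitting exists at late rational times with $X(t)\in S$. At those times $z_{X(t)}\le\Lambda^{|S|}\min_Sz$. For $j\in S$, the weight $z_j$ grows by a factor at most $e$ between visits to $j$. Hence eventually $z_j\ge c|z|$ on $S$.

It follows that $\log|z|$ grows at least linearly, whereas $\log z_j=o(t)$ outside $S\cup\partial S$. So, after decreasing $c$, we may add to $\mathcal E$ the conditions that the trajectory is good, that $z_j\ge c|z|$ on $S$ at all times, and that $|z(s)|\ge ce^{cs}|z(0)|$.

**Step 2: $\alpha\to0$.** Suppose not. Since $\log\alpha$ is Lipschitz in time, there are rational times $t\to\infty$ with $X(t)\in S$ and sets $U\ni X(t)$ splitting $S$ such that $\kappa_U\le C|z|$.

From such a state, the probability of staying in $U$ until time $\theta$ is
$$\tilde E\exp\Big(-\int_0^\theta\sum_{j\notin U}a_{Xj}z_j\,ds\Big),$$
where $\tilde E$ refers to the process with jumps across the cut suppressed. The integral is at most $C_\theta\kappa_U\int_0^\theta ds/z_X$. By Jensen's inequality and Lemma 6, the probability is bounded below along our sequence of times.

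But on $\mathcal E$, staying in $U$ forces $c^2e^{c\theta}|z(0)|\le z_j(\theta)\le e\,z_j(0)$ for $j\in S\setminus U$. This is impossible for large $\theta$, which contradicts (L).

**Step 3: $v\to x$.** Fix $\theta,\varepsilon>0$, and consider a late rational time with $X\in S$. By (10), (L), Lemma 7 and Step 2, some trajectory in $\mathcal E$ starting from this state satisfies
$$\Big|q_j\log\frac{z_j(s)}{z_j(0)}-\int_0^sv_j\,dr\Big|\le\varepsilon\qquad(s\le\theta,\ j\in S).$$
Integrate the decreasing function $1/z_j$ against the expression inside the absolute value. This gives
$$\frac{q_j}{z_j(0)}-\frac{q_j}{z_j(\theta)}=\int_0^\theta\frac{ds}{|z(s)|}+O\Big(\frac\varepsilon{|z(0)|}\Big).$$
The integral does not depend on $j$. So at the chosen time, $|q_i/v_i-q_j/v_j|\le C(\varepsilon+e^{-c\theta})$ for $i,j\in S$. By (10), the gaps between such times tend to zero. As $v$ is Lipschitz in time, $v\to x$. ∎

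Thus $L(k)/k\to x$, which is an equilibrium with $H=H(x)=1/|q|$. Since $\frac d{dt}\log|z|=(Av)_{X(t)}$, relation (10) gives first
$$[\log|z|]=(H+o(1))(t'-t)+o(1),$$
then $[T]=(x+o(1))(t'-t)+o(1)$, and finally
$$[\log z_j]=((Ax)_j+o(1))(t'-t)+o(1).\tag{13}$$
As $z_j\le|z|\sim k$, this proves (S1), the exponents in Theorem 1, and $S\cup\partial S\subset\mathcal R$.

Every vertex of $\mathcal R$ has a neighbour $i$ with $T_i(\infty)=\infty$, and then $(Ax)_i=H$ by (11). Such an $i$ lies in $S\cup\partial S$, and it lies in $S$ if $x$ is strictly stable. This proves all of Theorem 1 except (S2).

## 4. Excluding unstable limits

We use the standard entropy inequality
$$P'(B)\log(1/P(B))\le\mathrm{KL}(P'\|P)+\log2.\tag{14}$$

**Proposition 9.** *Almost surely, $S$ is connected and (S2) holds.*

*Proof.* Fix a deterministic equilibrium $x$, with support $S$ and $H>0$, that violates the conclusion. We find $\varepsilon>0$ such that the event
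$$\mathcal B=\{\lim v\text{ has support }S\text{ and }|\lim v-x|<\varepsilon\}$$
is null. A countable cover then finishes the proof. The constants below do not depend on $\varepsilon$.

Let $\mathcal E$ be the set of good trajectories, with $c=\frac12\min_Sx$, such that $|v(s)-x|\le\varepsilon$ and $|z(s)|\le2|z(0)|e^{1.2Hs}$ for all $s$. Equilibria with the same support have the same $H$, so $\mathcal E$ holds eventually on $\mathcal B$. If $\mathbb P(\mathcal B)>0$, then (L) and Proposition 8 give a sequence of good states $(o,z)$ with
$$P_{o,z}(\mathcal E)\to1,\qquad\alpha=\alpha(z)\to0.$$

**An unstable direction.** Put $\Sigma(v)=\operatorname{diag}(v)-vv^{\mathsf T}$ and $J=\Sigma(x)A$. We choose a set $K$, a vector $y$ and numbers $0\le\gamma<\lambda$ such that
$$Jy=\lambda y,\qquad y_K>0,\qquad\kappa_K(z)\le C\kappa(z),\qquad\alpha(z(s))\le C\alpha e^{\gamma s}\ \text{ on }\mathcal E .$$

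Suppose $S$ is connected. Then $\kappa\asymp|z|^2$, and we take $\gamma=0$. On zero-sum vectors supported in $S$, the operator $J$ is self-adjoint for the inner product $\sum y_jy_j'/x_j$, with quadratic form $y\cdot Ay$. Since (S2) fails, it has an eigenvector $y$ with eigenvalue $\lambda>0$. Take $K=\{j:y_j>0\}$.

Suppose $S$ is disconnected. Choose $K$ with $\kappa_K\le C\kappa$ such that $K\cap S$ is a nonempty proper union of components of $S$. This is possible: either a cut attaining $\kappa$ has this form, or $\kappa\asymp|z|^2$ and any component will do. Then $y=\Sigma(x)1_K$ satisfies $Jy=Hy$ and $y_K=x_K(1-x_K)>0$. Since $\kappa$ is nondecreasing in time, we may take $\gamma=0.6H$ and $\lambda=H$.

There are finitely many choices of $K$, so all constants can be taken uniform. In both cases, $\ell=Ay$ satisfies
$$\ell^{\mathsf T}J=\lambda\ell^{\mathsf T},\qquad \ell\cdot\Sigma(x)1_K=\lambda y_K>0.$$

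**A displacement of size $\Lambda\alpha$ has bounded cost.** Fix a large $\Lambda$. Put $\delta=\Lambda\alpha$, and tilt using $K$ and $\delta_s=\delta(1-s)_+$. By Lemma 6,
$$\mathrm{KL}(P'_{o,z}\|P_{o,z})\le\delta^2E'\int_0^11_{\{X\notin K\}}\sum_{j\in K}a_{Xj}z_j\,ds\le C\delta^2\frac{\kappa_K}{|z|}\le C\Lambda^2.$$
So $P'_{o,z}(\mathcal E)\to1$ as well, by (14).

**Later noise cannot undo it.** Run independent processes under $P_{o,z}$ and $P'_{o,z}$, marking the second with primes. Suppose both lie in $\mathcal E$, and put $D=T'-T$.

We have $\log z'-\log z=AD$, and the differential of $h\mapsto e^h/|e^h|$ is $\Sigma$. So $v'-v=J_sD$ for matrices $J_s=J+O(\varepsilon)$. Hence
$$D(s)=\int_0^sJ_rD(r)\,dr+\zeta(s),\qquad\zeta=b+\xi'-\xi,\qquad b(s)=\int_0^s\Big(\frac{\mu'}{|\mu'|}-v'\Big)dr.$$
The function $f=D-\zeta$ is Lipschitz, vanishes at $0$, and satisfies
$$\dot f-Jf=J\zeta+(J_s-J)D.\tag{15}$$

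Choose $\beta\in(\gamma,\lambda)$ that is not the real part of an eigenvalue of $J$, and set $\|f\|=\int_0^\infty e^{-\beta s}|f(s)|ds$. Then $\|f\|\le C\|\dot f-Jf\|$. This follows by variation of constants, forward from $0$ on the spectral subspace below $\beta$ and backward from $\infty$ on the one above $\beta$. For small $\varepsilon$, (15) therefore gives $\|D\|\le C\|\zeta\|$.

Now pair (15) with $e^{-\lambda s}\ell$ and integrate. The left side integrates to zero, so
$$\Big|\int_0^\infty e^{-\lambda s}\,\ell\cdot\zeta(s)\,ds\Big|\le C\varepsilon\|\zeta\|.$$
On the other hand, $\dot b=\delta_s(\Sigma(x)1_K+O(\varepsilon+\delta))$. Thus $\|b\|\le C\delta$ and $\int_0^\infty e^{-\lambda s}\ell\cdot b\,ds\ge c\delta$. For small $\varepsilon$, it follows that
$$\|\xi\|+\|\xi'\|\ge c\Lambda\alpha\quad\text{whenever both trajectories lie in }\mathcal E.$$

By (12), both $E[1_{\mathcal E}\|\xi\|]$ and $E'[1_{\mathcal E}\|\xi'\|]$ are at most $C\alpha$, with $C$ independent of $\Lambda$. So $P_{o,z}(\mathcal E)P'_{o,z}(\mathcal E)\le C/\Lambda$ far along the sequence. Both factors tend to 1, which is a contradiction for large $\Lambda$. ∎

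This completes the proof of Theorem 1.

## 5. Triangle-free graphs: proof of Theorem 3

For the adjacency matrix of a loopless graph, the support of a stable equilibrium is complete $d$-partite for some $d\ge2$, with mass $1/d$ on each part [BT, Theorem 2]. Without triangles, $d=2$ and $H=1/2$.

Fix such an equilibrium $x$, with parts $S_1,S_2$. Let $B_1\supset S_1$ be the set of vertices adjacent to every vertex of $S_2$, and define $B_2$ symmetrically. These are disjoint independent sets. No vertex has neighbours in both $S_1$ and $S_2$, so $B_1\cup B_2=\{Ax=1/2\}$. Put
$$\Gamma=(B_1\cup B_2)\setminus S,\qquad U=V\setminus(B_1\cup B_2).$$
Strict stability, and also maximality of $S$, means that $\Gamma=\emptyset$. Suppose $\Gamma\ne\emptyset$. As before, it suffices to show that the event $\mathcal B$ of Section 4 is null for small $\varepsilon$. There is now no repulsion, and we use an almost conserved quantity instead.

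Choose $\gamma\in(0,1/10)$ with $Ax<1/2-2\gamma$ on $U$. Let $\mathcal E$ be the set of good trajectories with $v_\Gamma(s)\to0$ such that, for all $s$,
$$|v(s)-x|\le\varepsilon,\qquad|z(s)|\ge\tfrac12|z(0)|e^{0.45s},\qquad v_\Gamma(s)\le2v_\Gamma(0)e^{\gamma s/8},\qquad v_U(s)\le2\varepsilon e^{-\gamma s}.$$
By (13), $\mathcal E$ holds eventually on $\mathcal B$. Since $S$ is connected, $\alpha\asymp|z|^{-1/2}$. So (12), with exponent $-0.225$, gives
$$E_{o,z}\Big[1_{\mathcal E}\sup_se^{s/5}|\xi(\infty)-\xi(s)|\Big]\le C|z|^{-1/2}.\tag{16}$$

**The displacement.** Assume $\mathbb P(\mathcal B)>0$. The proof of (L), applied to the filtration $\mathcal F_t$, gives $\mathbb E[P_{X(t),z(t)}(\mathcal E)\mid\mathcal F_t]\to1$ a.s. on $\mathcal B$.

Consider rational times $t\to\infty$ with $o=X(t)\in S$. Let $j$ maximize $Z_j(t)$ over $\Gamma$, and put $\delta=Z_j(t)^{-1/2}$. Then $\delta\to0$ and $|Z(t)|^{-1/2}=o(\delta)$.

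Obtain $z'$ from $z=z(t)$ by multiplying $z_j$ by $e^\delta$. By (9), the conditional law of $z'$ has relative entropy $Z_j(e^\delta-1-\delta)\le1$ with respect to that of $z$. By (14), for large $t$ we can choose $z$ such that $Z_i/2\le z_i\le2Z_i$ on $S\cup\Gamma$ and both $P_{o,z}(\mathcal E)$ and $P_{o,z'}(\mathcal E)$ exceed $1/2$.

By (16), there are trajectories in $\mathcal E$ from each of these two states with $|\xi(\infty)-\xi(s)|\le\varepsilon\delta e^{-s/5}$ for all $s$. We show that this is impossible.

**Two perturbed solutions.** For the first trajectory, put $u=v_j(0)$. Then $u\le\varepsilon$ and $v_\Gamma(0)\le Cu$. For each trajectory, define
$$h(s)=\log z(s)+A(\xi(\infty)-\xi(s)).$$
From now on $v$ denotes $e^h/|e^h|$, which changes each coordinate only by a factor $1+O(\varepsilon\delta)$. Then
$$\dot h=Av+O(\varepsilon\delta e^{-s/5}).$$
The difference $g=h'-h$ satisfies
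$$g(0)=\delta1_{\{j\}}+O(\varepsilon\delta),\qquad \dot g=(A\Sigma(x)+O(\varepsilon))g+O(\varepsilon\delta e^{-s/5}).$$
By (S2), all eigenvalues of $A\Sigma(x)$ are nonpositive. For small $\varepsilon$, Gronwall's inequality gives
$$|g(s)|\le C\delta e^{\gamma s/2}.\tag{17}$$
On the whole segment from $h(s)$ to $h'(s)$, we have $v_\Gamma\le Cue^{\gamma s/8}$ and $v_U\le C\varepsilon e^{-\gamma s}$.

**An almost conserved quantity.** Consider the following functions of $h$:
$$\phi=v_{B_1}-v_{B_2},\qquad Y=\log\frac{v_{B_1}}{v_{S_1}}-\log\frac{v_{B_2}}{v_{S_2}},\qquad\psi=\sum_{i\in B_1,\ k\in B_2,\ i\not\sim k}v_iv_k.$$
Write $O_*(F)$ for a function that is bounded by $CF$ together with its gradient in $h$. The pairs in $\psi$ lie in $\Gamma\times\Gamma$, so $\psi=O_*(v_\Gamma^2)$. Also $\nabla Y=O_*(v_\Gamma)$. Since $B_1$ and $B_2$ are independent sets, direct differentiation gives
$$\nabla\phi\cdot Av=-H(v)\phi+O_*(v_U),\qquad\nabla Y\cdot Av=\frac{\psi\,\phi}{v_{B_1}v_{B_2}}+O_*(v_\Gamma v_U).$$

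As $H(v)\ge1/3$, the first identity gives $|\phi|,|\phi'|\le Ce^{-\gamma s}$. Subtracting the equations for the two trajectories and using (17) gives $|\phi'-\phi|\le C\delta e^{-\gamma s/2}$. The second identity now yields
$$\Big|\frac d{ds}(Y'-Y)\Big|\le Cu^2e^{\gamma s/4}\,\delta e^{-\gamma s/2}+Cue^{\gamma s/8}\,\varepsilon\delta\big(e^{-\gamma s/2}+e^{-s/5}\big)\le C\varepsilon u\delta e^{-\gamma s/4}.$$

At time 0 we have $|Y'-Y|\ge(c-C\varepsilon)u\delta$, because $|\partial Y/\partial h_j|\ge v_j$. The constants do not depend on $\varepsilon$. So for small $\varepsilon$, the difference $Y'-Y$ stays bounded away from zero. But $v_\Gamma\to0$ on both trajectories, so both $Y$ and $Y'$ tend to zero. This contradiction proves Theorem 3. ∎

## References

[BT] M. Benaïm and P. Tarrès, Dynamics of vertex-reinforced random walks, *Ann. Probab.* 39 (2011), 2178–2223.

[LA] V. Losert and E. Akin, Dynamics of games and genes: discrete versus continuous time, *J. Math. Biol.* 17 (1983), 241–251.

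[LV] V. Limic and S. Volkov, VRRW on complete-like graphs: almost sure behavior, *Ann. Appl. Probab.* 20 (2010), 2346–2388.

[P] R. Pemantle, Vertex-reinforced random walk, *Probab. Theory Related Fields* 92 (1992), 117–136.

[PV] R. Pemantle and S. Volkov, Vertex-reinforced random walk on $\mathbb Z$ has finite range, *Ann. Probab.* 27 (1999), 1368–1388.

[RT] O. Raimond and P. Tarrès, Non-convergence to unstable equilibriums for continuous-time and discrete-time stochastic processes, arXiv preprint, November 2023.

[ST] C. Sabot and P. Tarrès, Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model, *J. Eur. Math. Soc.* 17 (2015), 2353–2378.

[T1] P. Tarrès, Pièges répulsifs, *C. R. Acad. Sci. Paris Sér. I* 330 (2000), 125–130.

[T2] P. Tarrès, Vertex-reinforced random walk on $\mathbb Z$ eventually gets stuck on five points, *Ann. Probab.* 32 (2004), 2650–2701.

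[T3] P. Tarrès, Localization of reinforced random walks, arXiv:1103.5536.

[V] S. Volkov, Vertex-reinforced random walk on arbitrary graphs, *Ann. Probab.* 29 (2001), 66–91.
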